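\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Stable blow-up of the density for an autonomous\\ Landau equation of Coulomb type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the density of a spatially homogeneous Landau equation in dimension three can become unbounded in finite time. The kernel is the Coulomb kernel multiplied by a Coulomb logarithm which depends only on the two speeds and lies between two positive constants. The equation is therefore autonomous and isotropic, and it has the usual conservation laws and $H$-theorem. Blow-up occurs for an open set of radial data containing smooth compactly supported functions. For any prescribed $r>1$, the kernel can be chosen so that the $L^r$ norm blows up. Since the kernel does not depend on time, the solution has to time its own collapse. It does so through a self-replicating cycle of delay, capture and evaporative cooling.
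\end{abstract}

\noindent{\it AMS subject classifications:} Primary: 35Q20, 35B44; Secondary: 82C40, 60H30.

\noindent{\it Key words and phrases.} Landau equation, Coulomb logarithm, density estimates, finite time blow-up, evaporative cooling.

\section{Introduction}

We consider the spatially homogeneous Landau equation
\begin{equation}\label{landau}
\partial_tf=\operatorname{div}_v\int_{\R^3}\Lambda(v,v_*)\frac{\Pi(v-v_*)}{|v-v_*|}
\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\,dv_*,
\end{equation}
where $\Pi(z)$ is the orthogonal projection on $z^\perp$. The symmetric positive function $\Lambda$ is the Coulomb logarithm. It is constant in Landau's model. Finer models let the kernel depend on both velocities, measured in the rest frame of the plasma; see for instance \cite{ZFL}. For every $\Lambda$, mass, momentum and energy are collision invariants, the $H$-theorem holds, and the equilibria are the Maxwellians.

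Gu\'erin, M\'el\'eard and Nualart \cite{GMN} obtained bounds for the density of the Landau process when the kernel of Maxwellian molecules is multiplied by a regular function lying between two positive constants. Upper bounds are also known for hard and moderately soft potentials \cite{DV,Wu,Sil}. In the Coulomb case, ellipticity and entropy dissipation have given conditional bounds \cite{GG,Sil}, an $L^1_tL^3_{v,\rm loc}$ estimate \cite{Des} and partial regularity \cite{GGIV}. Guillen and Silvestre \cite{GS} finally excluded blow-up for constant $\Lambda$, by proving that the Fisher information decreases. Their proof uses the precise form of the kernel. In the other direction, Chen \cite{Chen} obtained blow-up after increasing the reaction term, which destroys the conservation of mass and energy. The singularities of \cite{Bed} are spatially inhomogeneous and require very hard potentials.

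Our aim is to decide whether upper bounds in the Coulomb case tolerate a bounded factor in the kernel, as those of \cite{GMN} do. We prove that they do not, even if the factor is independent of time and rotation invariant. The blow-up is stable under radial perturbations of the datum. It also comes close to condensation, which the entropy forbids: balls of radius $\varrho\to0$ carry a mass at least $c\varrho^{2\delta}$, with $\delta>0$ as small as we wish.

The mechanism is evaporative cooling, well known for trapped gases \cite{LRW}. If slow particles collide among themselves and the fastest of them are removed, then a fixed fraction of the mass ends at arbitrarily small speeds. To repeat this at smaller scales, each removal must begin abruptly, and only after the previous cooling is complete. The idea of an autonomous self-replicating cascade with delayed transitions is due to Tao \cite{Tao}, who used it for an averaged Navier--Stokes equation. His construction does not apply here, as we have only a nonnegative density and binary collisions which increase the physical entropy. Our main tool is a family of thin shells of speeds, strongly coupled to much faster particles. Through these shells, the mass present in one region switches on a pure diffusion in another region, with negligible reaction. The resulting reduced equation can be studied with a few explicit test functions.

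Section 2 describes the radial equation and states the results. In Section 3 we build the kernel and derive the reduced equation. Section 4 treats the passage from one scale to the next, and Section 5 iterates it.

The letters $c$ and $C$ stand for positive constants which may differ between occurrences.

\section{The radial Landau equation and the main results}

\subsection{The radial equation}

We write radial functions as functions of $x=|v|^2$ or $y=|v_*|^2$, so that $dv=2\pi\sqrt x\,dx$. Primes denote derivatives in $x$.

\begin{defi}
A Coulomb logarithm is admissible if it is a symmetric function $\Lambda(x,y)$, bounded above and below by positive constants, Lipschitz in $(\log x,\log y)$, and independent of $y$ when $y/x$ is large enough.
\end{defi}

By a \emph{solution} on $[0,T)$ we mean a radial weak solution $f\ge0$ of \eqref{landau} in $C([0,T);L^1)$, bounded on compact time intervals, with $\nabla f\in L^2_{\rm loc}$. Set
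\[
\av\varphi=\int\varphi f\,dv,\qquad F(x)=\av{\one_{[0,x]}},\qquad D\varphi=\varphi'+\frac{\varphi}{2x},\qquad
k_0(x,y)=\frac{\min(x,y)}{\sqrt{\max(x,y)}}.
\]
We have $\Pi(v-v_*)v=\Pi(v-v_*)v_*$, and the angular mean of $|v\times v_*|^2|v-v_*|^{-3}$ is $\frac23k_0$. With $k=\frac83\Lambda k_0$, equation \eqref{landau} thus takes the classical isotropic form (cf.\ \cite{RMJ})
\begin{gather}
\frac d{dt}\av\varphi=-\int\varphi'(Af'+Bf)\,dv=\av{D(A\varphi')-B\varphi'},\label{weak}\\
A(x)=\av{k(x,\cdot)},\qquad B(x)=\av{D_yk(x,\cdot)}=-\int k(x,y)f'(y)\,dv_*.\notag
\end{gather}
In the language of \cite{GMN}, $D(A\varphi')-B\varphi'$ is the generator of the squared speed of the nonlinear Landau process. We denote by $A_0,B_0$ the coefficients given by $k_0$.

\begin{prop}\label{local}
Let $\Lambda$ be admissible and let $f_0\ge0$ be radial, continuous, bounded, integrable and nonzero. Then there is a solution with datum $f_0$. Solutions conserve mass, and energy if it is finite. If a maximal solution has a finite lifetime, its $L^2$ norm is unbounded.
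\end{prop}

\begin{proof}
Note that $D_yk_0=\frac32x^{-1/2}\one_{y<x}$. With $U(x)=\av{\max(x,\cdot)^{-1/2}}$, admissibility gives
\begin{equation}\label{coef}
cA_0\le A\le CxU,\quad |DA|\le CU,\quad |B|\le Cx^{-1/2}F(Cx),\quad |DB|\le C\big(f+x^{-3/2}F(Cx)\big).
\end{equation}
In $\R^3$ the equation reads $\partial_tf=\operatorname{div}(\alpha\nabla f+\beta f)$, where $\alpha=A/4x$, $\beta=Bv/2x$ and $\operatorname{div}\beta=DB$. Testing with cutoffs at $x\sim X$ shows that the mass crossing this region in time $t$ is $O(tX^{-3/2})$. This gives tightness and conservation of mass. Energy is conserved because $\av{DA-B}=0$ by symmetry.

Compute the coefficients from a function which has the mass of $f_0$, is bounded by $2\|f_0\|_\infty$, and has half of its mass in a fixed large ball. Then $\alpha$, $\beta$ and $\operatorname{div}\beta$ are bounded, and $\alpha$ is locally bounded below. The solutions of these linear problems are nonnegative, tight, bounded by $e^{Ct}\|f_0\|_\infty$ and locally equicontinuous \cite[Ch.~III]{LSU}. Schauder's theorem in $C([0,t];L^1)$ gives a solution for small $t$, which can be continued as long as it stays bounded.

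For a Lipschitz weight $\eta$, testing with $\eta^2f$ gives
\begin{equation}\label{energy}
\frac d{dt}\int\eta^2f^2dv+\int\eta^2Af'^2dv\le C\int\Big(A\eta'^2+\frac{B^2}A\eta^2\Big)f^2dv.
\end{equation}
Suppose that $\|f\|_2$ is bounded on a finite interval. On $\{|v|\le2\}$, $\alpha$ lies between two positive constants and $|\beta|\le C|v|^{-1/2}\in L^5$. The local boundedness theorem \cite[Ch.~III, \S8]{LSU} then bounds $f$ on $\{|v|\le1\}$. Moreover $A\ge c\min(x,x^{-1/2})$ and $B^2/A\le Cx^{-1/2}$. By \eqref{energy} and Hardy's inequality, $\iint Af'^2\,dv\,dt<\infty$. The one-dimensional Sobolev inequality gives $\int\sup_{x\ge1}f\,dt<\infty$. By \eqref{coef} and the maximum principle, $f$ is also bounded on $\{|v|\ge1\}$.
\end{proof}

\subsection{The main results}

\begin{thm}\label{main}
Let $0<\delta\le1/100$. There exist an admissible Coulomb logarithm $\Lambda\ge1$, a number $\sigma\in(0,1)$ and a nonnegative radial function $\bar f_0\in C_c^\infty(\R^3\setminus\{0\})$ with the following property. Let $f_0$ be as in Proposition~\ref{local}, with
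\[
\|f_0-\bar f_0\|_{L^1}+\|(1+|v|)^{5/4}(f_0-\bar f_0)\|_{L^2}
\]
small enough. Then every maximal solution of \eqref{landau} with datum $f_0$ satisfies:
\begin{itemize}
\item[\rm(a)] its lifetime $T$ is finite;
\item[\rm(b)] there are times $t_n\uparrow T$ such that $\displaystyle\int_{|v|^2\le2\sigma^n}f(t_n,v)\,dv\ge c\,\sigma^{\delta n}$.
\end{itemize}
Moreover $\Lambda(Nx,Ny)=\Lambda(x,y)$ for some $N>1$.
\end{thm}

\begin{cor}
For every $r>1$ there is an admissible $\Lambda$ for which the $L^r$ norm and the Fisher information become unbounded in finite time, for an open set of radial data.
\end{cor}

Indeed, take $\delta<\frac32(1-\frac1r)$ and use H\"older's inequality in (b). The $L^3$ norm is unbounded as well, and it is controlled by the Fisher information.

\begin{rem}
If $\Lambda$ is evaluated at $(v-u,v_*-u)$, where $u$ is the conserved mean velocity, the equation becomes Galilean invariant and our solutions are unchanged. However, $\Lambda$ is not a function of $|v-v_*|$ alone, and we do not know whether blow-up can occur in that smaller class. Our $\Lambda$ is discontinuous at zero velocity, and $\sup\Lambda/\inf\Lambda$ is very large.
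\end{rem}

\section{The kernel and the reduced equation}

\subsection{Construction of the kernel}

The parameters are chosen in the following order. First come absolute constants: $m$ and $R$ large, $\theta$ and $\mu$ small. Then $\sigma$ is small, so that in particular $\sigma^\delta\le\mu$ and $20\sigma^{1/4}\le\mu^2$. Then $J$ is a large integer, and
\[
N=\sigma^{-J},\qquad H=N^{1/4},\qquad s=H^{-1/2},\qquad\varepsilon=H^{-2}.
\]
Finally $\ell$ is small and $L$ is large. Constants $C_\sigma$, $C_H$, $C_\ell$ depend only on the parameters up to the one indicated. We write $H^C$ for a power of $H$ with an absolute exponent \emph{independent of $m$}; it absorbs the constants $C_\sigma$. The symbol $o_L(1)$ refers to $L\to\infty$.

\medskip\noindent\emph{Profiles.} Put $a=1/2$. Let $\omega$ be positive and locally Lipschitz, with $\omega(\sigma x)=\omega(x)$ and $\omega=1$ on $[2\sigma,0.05]$. On $[0.05,2]$ it is a fixed function, equal to $x^2$ on $[0.1,0.6]$ and to $x^5$ on $[0.9,1.1]$. Define
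\[
g(x)=\int_x^\infty\frac{\omega(y)}{y^2}dy,\qquad
P(x)=\min\big(1,(10x-1)_+\big)\frac{x^{3/2}}{\omega(x)},\qquad
K(x)=(\sqrt x-\sqrt a)_+\frac{x^{3/2}}{\omega(x)}.
\]
Then $c\le xg(x)\le C$, $g(\sigma x)=g(x)/\sigma$, $P+K\le Cx^2$ and $|DP|+|DK|\le Cx$. Direct computation gives
\begin{gather}
D(Pg')\le0,\qquad D(Kg')=-\frac1{2x}\one_{x>a},\label{super}\\
DP\ge0\text{ on }(0,0.2),\quad DP=0\text{ on }(0.2,0.6),\quad DP\le0\text{ and }DK\le-c\text{ on }(0.9,1.1).\label{signs}
\end{gather}
Let $\chi=(x-\sigma)_+$ on $[0,a]$, decreasing linearly to $0$ on $[a,0.6]$, and $0$ afterwards.

\medskip\noindent\emph{Sensors.} Let $\zeta^S$ and $\zeta^Z$ be smooth with values in $[0,1]$. The first equals $1$ on $[0.1,2]$ and is supported in $[0.09,3]$. The second equals $1$ on $[\sigma^3,0.6]$ and is supported in $[\sigma^3/2,0.7]$. Put
\[
\zeta^Y=(x-0.75)_+^2(0.85-x)_+^2,\qquad \zeta^P=s\zeta^S+H\zeta^Y,\qquad\zeta^K=R\zeta^P+RH\zeta^Z.
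\]

\noindent\emph{Scales.} For $j\in\Z$ let $\chi_j(x)=\chi(x/\sigma^j)$, and likewise for the sensors. Let $\Theta$ be a smooth nonincreasing cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $w_j$ be the integer power of $N$ such that
\begin{equation}\label{wall}
N\sigma^j\le w_j<N^2\sigma^j.
\end{equation}
Set $P_j(x)=\sigma^{2j}P(x/\sigma^j)\Theta(x/w_j)$, and define $K_j$ in the same way.

\medskip\noindent\emph{Thin shells.} We take $\log(1/\sigma)/\ell$ to be an integer. Let $0\le\gamma\le1$ be a nonzero smooth $\ell$-periodic function of $\log x$, supported in a fraction $\ell$ of each period. Let $\hat\gamma$ be $\gamma$ divided by its mean in $\log x$. The set $\{\gamma>0\}$ has relative measure at most $C\ell$ in each dyadic interval.

\medskip
The kernel is
\begin{align}
k(x,y)&=\varepsilon k_0(x,y)+\sum_j\sigma^{j/2}\chi_j(x)\chi_j(y)+k_1(x,y)+k_1(y,x)+k_2(x,y)+k_2(y,x),\label{kernel}\\
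k_1(x,y)&=\hat\gamma(y)\sum_j\sigma^{-3j/2}\big(P_j(x)\zeta^P_j(y)+K_j(x)\zeta^K_j(y)\big),\notag\\
k_2(x,y)&=L^{3/5}\gamma(x)\,xy^{-1/2}\Big(1-\Theta\Big(\frac y{Lx}\Big)\Big).\notag
\end{align}
The sums are locally finite and vanish unless $C_H^{-1}\le y/x\le C_H$. Hence $k/k_0$ is admissible and invariant under dilation by $N$. A change of the unit of time gives $\Lambda\ge1$.

If $f$ is a solution, then for $M_n>0$ the function
\begin{equation}\label{rescale}
M_n^{-1}\sigma^{3n/2}f\big(t_n+M_n^{-1}\sigma^{3n/2}t,\ \sigma^nx\big)
\end{equation}
solves the same equation, with $w_j$ replaced by $\sigma^{-n}w_{j+n}$. These numbers still satisfy \eqref{wall}, which is all that we use about them until Section 5.

We shall see that the equation is well approximated by the one with generator
\begin{gather*}
\cL\varphi=\varepsilon\big(D(A_0\varphi')-B_0\varphi'\big)+\sum_j\cC_j\varphi+\sum_jD\big((p_jP_j+q_jK_j)\varphi'\big),\\
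\cC_j\varphi=\sigma^{j/2}\big(\av{\chi_j}D(\chi_j\varphi')-\av{D\chi_j}\chi_j\varphi'\big),\qquad
p_j=\sigma^{-3j/2}\av{\zeta^P_j},\qquad q_j=\sigma^{-3j/2}\av{\zeta^K_j}.
\end{gather*}
Each $\cC_j$ conserves energy: $\av{\cC_jx}=0$.

Here is the role of the terms with $j=0$. Mass waits near $x=1$, where a diffusion of strength $s$ spreads it slowly. When it reaches the sensor $\zeta^Y$, a strong pulse $P$ throws part of it below $a$. This part activates the diffusion $K$, which clears the region $x>a$ and so ends the pulse. Then $\cC_0$ drives the evaporation across $x=a$, and the survivors gather near $x=\sigma$.

\subsection{Energy estimates}

Let $G_j=\min(1,g/g(a\sigma^j))$. Let $e=(x-1)_+$ for $x\le a/\sigma$, and $e=(a/\sigma-1)G_{-1}$ beyond.

\begin{defi}
A density is \emph{loaded} if $\av{G_{-1}}=1$ and
\[
\av e<\theta,\quad\av{(1-x)_+}<H^{-1/10},\quad\int_{x\le1/20}f^2dv<H^{-m},\quad\int\max(1,x)^{5/4}f^2dv<H^m.
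\]
An interval $[0,t_*]$, with $t_*\le H^{3/5}$, is \emph{controlled} if $f(0)$ is loaded and, on this interval,
\begin{itemize}
\item[\rm(C1)] $F(x)\le H^{1/20}x^\delta$ for $x\ge1$, and $F(N^6x)-F(x)\ge1$ for $1\le x\le L^{20}$;
\item[\rm(C2)] $F(2)-F(\sigma^2)\ge H^{-1/20}$ and $\int_0^{t_*}\av{\zeta^Z}dt\le H^{1/10}$;
\item[\rm(C3)] $F(0.9\sigma)\le H^{-m/4}$ and $\int_{x\le\sigma/20}f^2dv\le H^{-m/2}$.
\end{itemize}
\end{defi}

A loaded density satisfies $F(2)\ge1-\theta$, since $G_{-1}\le\one_{x\le2}+e$. On a controlled interval, the Cauchy--Schwarz inequality gives
\begin{equation}\label{mass}
F(x)\le C_\sigma H^{1/20}\min(x^{3/4},x^\delta),\qquad F(x)\le C_\sigma H^{-m/4}x^{3/4}\ \text{ for }x\le0.9\sigma.
\end{equation}
In particular $U\le C_\sigma H^{1/20}$. From (C1), (C2) and the terms $\varepsilon k_0$ and $k_2(x,y)$, we obtain
\begin{equation}\label{lower}
\begin{gathered}
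A\ge H^{-3}\min(x,x^{-1/2}),\qquad A\ge c_H\sqrt x\quad(1\le x\le L^{20}),\\
A\ge c_HL^{1/10}\gamma(x)\,x(1+x)^{-1/2}\quad(x\le L).
\end{gathered}
\end{equation}
Our weights must be constant on the thin shells, where $A$ is huge. So let $\xi(x)$ be the length of $[0,x]\cap\{\gamma=0\}$. It satisfies $(1-C\ell)x\le\xi\le x$. Put
\[
W=\int\max(1,\xi)^{5/4}f^2dv,\qquad\cD=\int\max(1,\xi)^{5/4}Af'^2dv.
\]

\begin{lem}\label{L2}
If $m$ is large enough, then on a controlled interval
\[
W\le6H^m,\qquad\int_0^{t_*}\cD\,dt\le C_H,\qquad\int_{x\le\sigma/20}f^2dv\le2H^{-m}.
\]
\end{lem}

\begin{proof}
\emph{The drift.} Write $B=\bar B+B_1+B_2+B_3+B_4$, where $B_1,\dots,B_4$ come from the last four terms of \eqref{kernel}, in order. Let $b=\min(x^{1/4},x^{\delta-1/2})$. The formula $B=\av{D_yk}$ and \eqref{mass} give
\begin{equation}\label{drift}
\begin{gathered}
|\bar B|\le H^Cb,\qquad|B_1|\le C_\ell b,\qquad|B_2|\le C_\ell\gamma b,\\
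|B_3|\le CL^{-9/10}x^{-1/2}F(2Lx)\le C_HL^{-3/20}b,\\
|B_4|\le C_\ell L^{3/5}x^{-1/2}F(x/L)\le C_\ell L^{-1/15}x^{1/6}.
\end{gathered}
\end{equation}
In the last line we used $F(z)\le C_Hz^{2/3}$. For $x\le X_*:=L^{1/100}$, the second formula for $B$, Cauchy--Schwarz and the third bound in \eqref{lower} also give
\begin{equation}\label{B1}
B_1^2\le C_\ell L^{-1/10}x^{3/2}(1+x)^{1/2}\cD.
\end{equation}
It follows that
\begin{equation}\label{V}
\bar B^2/A\le H^Cx^{-1/2}\max(1,x)^{2\delta},\qquad B_i^2/A\le o_L(1)\big(x^{-3/4}+x^{-1/8}+\cD\big).
\end{equation}
Indeed, for $x\le X_*$ use \eqref{B1} for $B_1$, and the third bound in \eqref{lower} for $B_2$. For $B_4$, use the second bound in \eqref{lower} on $[1,L^{20}]$, and $|B_4|\le C_\ell x^{0.04-1/2}$ beyond. In all other cases the first bound in \eqref{lower} suffices.

\emph{The diffusion.} On $\{\gamma=0\}$,
\begin{equation}\label{Aoff}
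A=\varepsilon A_0+\sum_j\sigma^{j/2}\av{\chi_j}\chi_j+\sum_j(\hat p_jP_j+\hat q_jK_j)+A_4,\qquad0\le A_4\le L^{-2/5}\sqrt xF(x).
\end{equation}
Here $\hat p_j,\hat q_j$ are defined like $p_j,q_j$, with an extra factor $\hat\gamma$. The primitive of $\hat\gamma-1$ in $\log x$ is bounded by $\ell$. Integrating by parts,
\begin{equation}\label{riemann}
|\hat p_j-p_j|+|\hat q_j-q_j|\le H^C\ell\,\sigma^{-3j/2}\int_{\sigma^{j+3}/2\le x\le3\sigma^j}(f+x|f'|)\,dv.
\end{equation}
By \eqref{lower}, $\int_{X\le x\le2X}x|f'|\,dv\le H^C\sqrt\cD\max(1,X)^{11/8}$. Hence $A\le H^C(1+\ell\sqrt\cD)x^{15/8}$ on $\{\gamma=0,\ x\ge1\}$.

\emph{The bound on $W$.} Apply \eqref{energy} with $\eta=\max(1,\xi)^{5/8}$, which is justified by truncating the weight:
\[
\dot W+\cD\le H^C\int(x^{-3/4}+x^{-1/8})\eta^2f^2dv+\big(H^C\ell\sqrt\cD+o_L(1)\cD\big)W.
\]
Outside a ball of radius $H^C$, the first term contributes at most $H^{-1}W$. Inside, $Af'^2\ge H^{-C}|\nabla f|^2$. The inequalities of Hardy and Nash \cite{Nash} on this ball, with \eqref{mass}, bound the inner contribution by $\cD/4+H^C$. As long as $W\le H^{m+1}$, and for $\ell$ small and $L$ large, we get
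\[
\dot W+\cD/4\le H^{-1}W+H^C.
\]
The last exponent does not depend on $m$. For $m$ large, the first two claims follow.

\emph{The inner region.} We use an exponential weight, as in \cite{Davies}:
\[
\eta=\big(e^{-\sqrt H(\xi-\sigma/20)_+}-e^{-\sqrt H\sigma/40}\big)_+.
\]
It is supported in $x\le\sigma/10$, and $\eta'^2\le2H(\eta^2+e^{-\sqrt H\sigma/20})$. On this support $\chi_j=0$ for $j\le0$, and $P_j=K_j=0$ for $j\le1$. By \eqref{mass}, $\bar B^2/A\le H^{C-m/2}x^{-1/2}$ there. On the support of $\eta'$, \eqref{mass}, \eqref{Aoff} and \eqref{riemann} give
\[
A\le H^{-19/10}+H^{C-m/4}+H^C\ell(1+\sqrt\cD)+o_L(1).
\]
Hardy's inequality absorbs the powers of $x$ in \eqref{V} into the dissipation, leaving $H^{C-m/2}\int\eta'^2f^2dv$. For $m$ large, $W_0=\int\eta^2f^2dv$ therefore satisfies
\[
\dot W_0\le\lambda(t)\big(W_0+e^{-\sqrt H\sigma/20}W\big),\qquad\int_0^{t_*}\lambda\,dt\le H^{-1/4}.
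\]
Since $W_0(0)\le H^{-m}$, the third claim follows.
\end{proof}

\subsection{The reduced equation}

From now on, a \emph{test function} is Lipschitz, piecewise $C^{1,1}$, constant on $[0,\sigma/20]$, and a multiple of $g$ (possibly zero) near infinity. A corner produces a Dirac mass in $\cL\varphi$. This is meaningful because $f(t,\cdot)$ is continuous for almost every $t$. Put
\[
\varphi^\flat(x)=-\int_x^\infty\varphi'(y)\one_{\gamma(y)=0}\,dy.
\]
This operation commutes with the rescaling \eqref{rescale}. We have $|G_j^\flat-G_j|\le C\ell G_j$. For a fixed $\varphi$, $|\av{\varphi^\flat-\varphi}|\le C_H\ell\le H^{-m}$ on a controlled interval.

\begin{prop}\label{reduced}
On a controlled interval there is a function $\cR\ge0$ with $\int\cR\,dt\le H^{-m}$ such that, for every test function,
\[
\Big|\frac d{dt}\av{\varphi^\flat}-\av{\cL\varphi}\Big|\le\|x\varphi'\|_\infty\cR(t).
\]
\end{prop}

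\begin{proof}
Let $\mathcal J=Af'+Bf$, and let $\bar{\mathcal J}$ be the analogous flux for $\cL$. By \eqref{weak} we may take
\[
\cR=\int_{x\ge\sigma/20}x^{-1}\big(|\bar{\mathcal J}|\one_{\gamma>0}+|\mathcal J-\bar{\mathcal J}|\one_{\gamma=0}\big)dv.
\]
It suffices to show that $\int\cR\,dt\to0$ when $L\to\infty$ and then $\ell\to0$. We sum over dyadic shells $X\le x\le2X$. On such a shell, Lemma~\ref{L2} and \eqref{lower} give
\[
n_0:=X^{3/4}\|f\|_{L^2(dv)}\le C_HX^{1/8},\qquad n_1:=X^{7/4}\|f'\|_{L^2(dv)}\le C_H\sqrt\cD\,X^{11/8}.
\]
For $X\le L^{19}$ they give the better bounds
\begin{equation}\label{sup}
n_1\le C_H\sqrt\cD\,X^{7/8},\qquad\sup f\le CX^{-3/2}(n_0+\sqrt{n_0n_1})\le C_H(1+\cD)^{1/4}X^{-1}.
\end{equation}
The set $\{\gamma>0\}$ contributes at most $C_H\sqrt\ell\,X^{\delta-3/2}(n_0+n_1)$, which is summable.

On $\{\gamma=0\}$,
\[
\mathcal J-\bar{\mathcal J}=\sum_j\big((\hat p_j-p_j)P_j+(\hat q_j-q_j)K_j\big)f'+A_4f'+(B_1+B_4)f.
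\]
Consider the sum over $j$. For each fixed $X$ it contributes $O(\ell(1+\cD))$, by \eqref{riemann}. For $X\le L^{18}$, bound the four rates by $C_H$ times the supremum of $f$ on the corresponding sensor. By \eqref{sup}, the contribution is at most $C_H(1+\cD)X^{-1/8}$, uniformly in $\ell$, so dominated convergence applies. For $X\ge L^{18}$ it is at most $C_\ell\sqrt\cD X^{\delta-1/8}$, and these terms sum to $o_L(1)\sqrt\cD$.

The term $A_4$ contributes at most $C_HL^{-2/5}\sqrt\cD X^{\delta-1/8}$, and $B_4$ at most $C_\ell L^{-1/15}X^{\delta-5/6}$. By \eqref{B1}, $B_1$ contributes at most $C_\ell L^{-1/20}\sqrt\cD F(X_*)$ on the whole region $x\le X_*$. On each later shell it contributes at most $C_\ell X^{2\delta-3/2}$. We conclude with $\int\cD\,dt\le C_H$.
\end{proof}

\section{The passage to the next scale}

\begin{prop}\label{step}
Let $f(0)$ be loaded. As long as the solution exists and satisfies {\rm(C1)}, the elapsed time interval is controlled, up to a time $t'<H^{3/5}$ at which
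\[
M':=\av{G_0}(t')\in[\mu,1-\mu]\quad\text{and}\quad\sigma^{3/2}f(t',\sigma\,\cdot)/M'\ \text{ is loaded}.
\]
\end{prop}

The essential point is that $\mu$ does not depend on $\sigma$. We argue by continuity. We work on a controlled interval and show along the way that (C2) and (C3) hold with room to spare, and that the elapsed time is $O(\sqrt H)$. In this section $o(1)$ refers to $H\to\infty$, and constants without a subscript do not depend on $\sigma$. We abbreviate
\[
S=\av{\zeta^S},\quad Y=\av{\zeta^Y},\quad Z=\av{\zeta^Z},\qquad p=p_0=sS+HY,\quad q=q_0=Rp+RHZ.
\]
We fix a smooth nonincreasing function $\rho\le1$, constant on $[0,0.05]$ and equal to $1-x$ on $[0.1,\infty)$.

\subsection{The negligible terms}

The first lemma expresses the delay: the next scale does not start before the present one has finished.

\begin{lem}\label{delay}
On a controlled interval,
\[
\int_0^{t_*}\sum_{j=1}^{2J+2}(p_j+q_j)\,dt\le C_\sigma H^{-2/5},\qquad\av{(\sigma-x)_+}\le H^{-1/8},\qquad F(0.9\sigma)\le\tfrac12H^{-m/4}.
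\]
\end{lem}

\begin{proof}
The supports of the sensors give $p_1+q_1\le C_\sigma(sZ+HF(0.9\sigma))$, and $p_j+q_j\le H^CF(0.9\sigma)$ for $2\le j\le2J+2$. With (C2) and (C3), this proves the first bound for $m$ large. Larger indices never act on test functions, by \eqref{wall}.

Let $y_i=\av{\rho(x/\sigma)_+^{2i}}$ for $1\le i\le m$, and $y_0=F(\sigma)\le H^{1/20}$. On $x<\sigma$, only the Coulomb term and the indices $j\ge1$ act. The coefficients of $\cC_1$ are at most $C_\sigma F(0.9\sigma)$. Since $y_i(0)\le CH^{-m/2}$, Proposition~\ref{reduced} gives
\[
\sup y_i\le C_\sigma H^{-m/2}+C_\sigma H^{-2/5}\sup y_{i-1}.
\]
Hence $y_i\le C_\sigma H^{1/20-2i/5}$. The cases $i=1$ and $i=m$ give the other two bounds.
\end{proof}

Lemmas \ref{L2} and \ref{delay} improve (C3). We also record that
\begin{equation}\label{rates}
p_j+q_j\le CRH^{21/20}(\sigma^j)^{\delta-3/2}\qquad(j\le0).
\end{equation}

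\emph{In the rest of this section, differential inequalities are meant after integration over an arbitrary subinterval, up to an error $o(1)$ uniform in the subinterval.} We apply Gronwall's lemma only with coefficients whose integrals are bounded independently of $H$.

Let $\varphi$ be a test function independent of $H$. Assume that it is constant on $[0,0.7\sigma]$, has only concave corners, and is a nonnegative multiple of $g$ near infinity. Then
\begin{equation}\label{basic}
\frac d{dt}\av\varphi\le\Big\langle\one_{x\le N}\sum_{j\le0}\Big(\cC_j\varphi+D\big((p_jP_j+q_jK_j)\varphi'\big)\Big)\Big\rangle.
\end{equation}
Indeed, the corners give nonpositive terms. The remaining Coulomb terms contribute at most $C_\sigma\varepsilon H^{7/10}$. The indices $j\ge1$ contribute at most $C_\sigma H^{1/20-2/5}$, by Lemma~\ref{delay}. The region $x>N$ contributes at most $C_\sigma H^{17/10}N^{\delta-1}$, by \eqref{rates}.

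The cutoffs $\Theta(x/w_j)$ equal $1$ in \eqref{basic}, so \eqref{super} applies. Wherever $\varphi=g$, we also have $\sum_j|\cC_j\varphi|\le C_\sigma x^{-3/2}F(x/\sigma)g$. Set
\[
u_j=\av{G_j\one_{a\sigma^j<x\le N}}\qquad(j=0,-1).
\]
Then \eqref{basic} gives
\begin{equation}\label{G}
\frac d{dt}\av{G_j}\le\big(-cq_j+C_\sigma H^{1/20}\big)u_j.
\end{equation}
By (C2), $q_{-1}\ge\sigma^{3/2}H^{19/20}$. Therefore
\begin{equation}\label{old}
F(a/\sigma)\le\av{G_{-1}}\le1+o(1),\qquad\int q_{-1}u_{-1}\,dt\le C,\qquad H^{1/20}\int u_{-1}\,dt=o(1).
\end{equation}

We shall use conservation of energy in the following form. Let $j\in\{0,-1\}$, and let $\varphi$ be as above and affine on $[\sigma^{j+1},a\sigma^j]$. Subtracting this affine function, we find
\begin{equation}\label{affine}
\av{\cC_j\varphi}\le C_\sigma H^{1/20}u_j.
\end{equation}

\subsection{Ignition}

\begin{lem}\label{ignition}
If $\theta$ is a small absolute constant, there are $c_*>0$ and a time $\bar t\le\sqrt H/c_*$ at which
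\[
\av{(a-x)_+}\ge2c_*,\qquad\av{G_0}\le1-2c_*.
\]
On $[0,\bar t]$ we have $F(2)-F(\sigma^2)\ge c_*$ and $\int Z\,dt\le3/H$. The constant $c_*$ depends only on $R$.
\end{lem}

\begin{proof}
We use the clock $\kappa=\int_0^tq\,dt$, which will stay below $3$. Then $\int Z\,dt\le3/H$. The coefficients of $\cC_0$ are $O(Z)$, so this operator is negligible in the whole proof. Recall also that $p\le q$.

\emph{Step 1: some mass crosses $x=1$.} Let $\varphi_1=(1-\sigma(1-\rho)/a)_+$. Initially $\av{\varphi_1}\ge0.9$. Consider the maximal initial interval on which
\[
\av{\rho_+}\le\theta,\qquad\av e\le\sqrt\theta,\qquad\av{\varphi_1}\ge1/2,\qquad\kappa\le1.
\]
There the mass of $[0.9,1.1]$ is at least $1/2-10\theta-10\sqrt\theta\ge1/3$. Thus $q\ge s/3$, and the interval has length at most $3\sqrt H$. Also $q_{-1}\ge\sigma^{3/2}H/3$, so $p_{-1}\le Cs+Cq_{-1}u_{-1}$. By \eqref{old}, $\int p_{-1}dt\le C$.

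Apply \eqref{basic} to $-\varphi_1$ and to $e-\rho_+$. Both are affine on $[0.1,a/\sigma]$. The operators $\cC_j$, $j\le-1$, are negligible by \eqref{old} and \eqref{affine}. On $x>a/\sigma$ the diffusions have the good sign. On $x<a/\sigma$ only $P$, $K$ and $P_{-1}$ act, and $P_{-1}$ vanishes for $x<0.1/\sigma$. Using \eqref{signs} and $|DP|+|DK|\le Cx$, we obtain
\begin{align*}
\frac d{dt}\av{\varphi_1}&\ge-C\sigma(q+p_{-1}),\\
\frac d{dt}\av{e-\rho_+}&\le q\big(-c+C\av{\rho_+}+C\av e\big)+Cp_{-1}\av e\le-\frac c2q+Cp_{-1}\av e.
\end{align*}
The first inequality keeps $\av{\varphi_1}\ge3/4$. The second and Gronwall's lemma give $\av e+\kappa\le C\theta$. These constants do not depend on $R$. For $\theta$ small, the interval can thus end only because $\av{\rho_+}=\theta$.

Applying \eqref{basic} to $\rho_+^2$ and then to $\rho_+^4$ gives $\av{\rho_+^4}\le C\kappa^2+o(1)$. Hence $F(0.9)\le C\theta^2\le\theta/4$. At the end of the interval, the mass of $[0.9,1-\theta/8]$ is therefore at least $\theta/2$.

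\emph{Step 2: spreading.} On $(0.1,1)$, in the clock $\kappa$, the generator is $D(h\varphi')$, where $h=K+(p/q)P$ is uniformly Lipschitz. Let $I=[\alpha,\beta]\subset[0.1,1]$ and suppose that $h\ge c_1$ on $I$. Put $Q=(x-\alpha)_+(\beta-x)_+$. For $n\ge2$, on $I$,
\[
D\big(h(Q^n)'\big)=nQ^{n-2}\big((n-1)hQ'^2-2hQ+QQ'Dh\big).
\]
This is at least $-C_nQ^n$. So a positive lower bound on $\av{Q^n}$ persists, up to a constant factor, while $\kappa\le3$.

Let $I'$ be the interval of radius $0.01$ around the midpoint of $I$. For $n$ large, the same expression is at least $cn^2Q^n-C_n\one_{I'}$, with $c$ depending on $c_1$. Suppose that the set $\{Q\ge c_1\}$ has mass at least $c_1$ at some time. Choose $n$ with $e^{cn^2}c_1^{n+1}\ge10$. Since $\av{Q^n}\le2$ at all times, Gronwall's lemma shows that the mass of $I'$ reaches a level $c_2(c_1)>0$ within one unit of $\kappa$.

We first take $I=[0.6,1]$, where $K\ge c$. Starting from the end of Step 1, the mass of $[0.79,0.81]$ reaches a fixed positive level. By persistence on $[0.6,1]$, this interval keeps a mass at least $c$ from the end of Step 1 on. So $S\ge c$ and $q\ge cs$, which bounds the elapsed time. By persistence on $[0.75,0.85]$, once the level is reached we keep $Y\ge c$. Since $q\le Rp(1+Z/Y)$, we then have $h\ge c/R$ on $[0.11,0.85]$.

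We now take $I=[0.11,0.85]$. Within one more unit of $\kappa$, the mass of $[0.47,0.49]$ reaches a level depending only on $R$. Call this time $\bar t$. Finally, $G_0\le G_{-1}-c\zeta^Y$, so $\av{G_0}\le1+o(1)-cY$.
\end{proof}

\subsection{Capture}

The pulse could carry the captured mass back across $x=a$. We show that it stops in time. Let $\varphi_2\le a$ be the function $(a-x)_+$, smoothly flattened so that it is constant on $[0,0.7\sigma]$ and unchanged on $[\sigma,\infty)$. Put $\Phi=\av{\varphi_2}$, so that $\Phi(\bar t)\ge c_*$.

\begin{lem}\label{capture}
There are absolute constants $R$ and $\mu$ such that, on $[\bar t,\bar t+H^{1/20}]$,
\[
\mu\le\Phi\le\av{G_0}\le1-\mu,\qquad\int u_0\,dt\le C/H.
\]
\end{lem}

\begin{proof}
Let $\tau=\int_{\bar t}^tp\,dt$ and $\tau_*=1+\log(2/c_*)$. We work as long as $\tau\le\tau_*$ and $\Phi\ge\mu$. Then $Z\ge\mu$ by (C3), so $q\ge\mu H$. Inequality \eqref{G} becomes
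\begin{equation}\label{G0}
\frac d{dt}\av{G_0}\le-cqu_0.
\end{equation}
This gives $\int u_0\,dt\le C/(\mu H)$ and $\av{G_0}\le1-c_*$.

The diffusion $K$ does not act on $\varphi_2$. By \eqref{signs}, $D(P\varphi_2')$ is negative only on $[0.1,0.2]$, where $\varphi_2\ge0.3$. Applying \eqref{basic} and \eqref{affine} to $-\varphi_2$, we get $\dot\Phi\ge-C_1p\,\Phi$. Hence
\begin{equation}\label{Phi}
\Phi\ge c_*e^{-C_1\tau}-o(1).
\end{equation}
On the other hand, $u_0\ge cY$ and $HY=p-sS$. Therefore
\[
qu_0=Rpu_0+RHZu_0\ge cRp(u_0+Z)-CRs.
\]
By (C1) and (C3), $\av{G_0}\le u_0+Z+o(1)$. Since $sH^{1/20}=o(1)$, \eqref{G0} yields
\[
\av{G_0}\le2e^{-c_0R\tau}+o(1).
\]
The constants $C_1$ and $c_0$ do not depend on $R$. Fix $R\ge1$ with $c_0R\ge C_1+1$, which also fixes $c_*$. As $\Phi\le\av{G_0}$, comparison with \eqref{Phi} gives $\tau\le\log(2/c_*)+o(1)<\tau_*$. With $\mu=\frac12c_*e^{-C_1\tau_*}$, \eqref{Phi} gives $\Phi>\mu$. So neither working assumption can fail.
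\end{proof}

On this interval $F(2)-F(\sigma^2)\ge\mu$ and $\int Z\,dt\le2H^{1/20}$. Together with Lemma~\ref{ignition}, this improves (C2).

\subsection{Evaporation and proof of Proposition \ref{step}}

Let $\nu=\av{\chi\one_{x\le a}}$ and $\theta'=\theta\sigma\mu/4$. Let $t'$ be the first time from $\bar t$ on at which $\nu+u_0\le2\theta'$. We claim that $t'\le\bar t+C_\sigma$.

Let $\psi\ge0$ be a nonincreasing $C^{1,1}$ function, constant on $[0,0.7\sigma]$, with $\psi'=-e^{\lambda x}$ on $[\sigma,a]$, and proportional to $g$ on $[a,\infty)$. By \eqref{super} and \eqref{signs}, all terms of \eqref{basic} containing $P_j$ or $K_j$ are nonpositive. On $(\sigma,a)$ we have $D\chi>0$ and
\[
\cC_0\psi=-e^{\lambda x}\Big(\av\chi D\chi+\big(\lambda\av\chi-\av{D\chi}\big)\chi\Big).
\]
Since $|\av{D\chi}|\le C$, we can choose $\lambda=C/\theta'$ so that $\cC_0\psi\le-\chi$ there whenever $\nu\ge\theta'$. If $\nu<\theta'$ and $t<t'$, then $u_0\ge\theta'$. In both cases
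\[
\frac d{dt}\av\psi\le-\theta'+C_\sigma H^{1/20}u_0.
\]
As $0\le\av\psi\le C_\sigma$, the claim follows from Lemma~\ref{capture}.

That lemma also gives $M'\in[\mu,1-\mu]$. It remains to check that the rescaled density is loaded. The normalization holds because $G_{-1}(x/\sigma)=G_0(x)$. At time $t'$,
\[
\sigma\av{e(x/\sigma)}\le\nu+u_0+o(1)<\theta\sigma M'.
\]
The bound on $\av{(1-x)_+}$ follows from Lemma~\ref{delay}. By Lemma~\ref{L2}, the two quadratic quantities are at most $2\sigma^{3/2}\mu^{-2}H^{-m}$ and $12\sigma^{1/4}\mu^{-2}H^m$. The choice of $\sigma$ completes the proof. \qed

\section{The blow-up}

It remains to propagate (C1). This condition says that the mass expelled at earlier scales stays far away, where it serves as a heat reservoir. Here we use that the cutoff points $w_j$ take only the sparse values $N^i$.

Choose $i_1$ with $N^{i_1}\ge N^2L^{20}$. Let $f^0$ and $f^1$ be smooth radial probability densities supported in $1<x<1+\theta/2$ and in $1<x<2$ respectively. Set
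\[
\bar f_0(x)=f^0(x)+\sum_{i=1}^{i_1}8^iN^{-3(i+2)/2}f^1(x/N^{i+2}).
\]
For a datum $f_0$ put $t_0=0$ and $M_0=\av{G_{-1}}(0)$. For $n=-iJ$ with $i\ge1$, put $t_n=0$ and $M_n=8^iM_0$. When $N$ is large and $f_0=\bar f_0$, the density $f_0/M_0$ is loaded, and for these negative $n$
\begin{equation}\label{init}
\av{G_{n-1}}(t_n)\le M_n,\qquad F(t_n,N^3\sigma^n)\ge\tfrac23M_n\quad\text{if }n\ge-i_1J,
\end{equation}
with strict inequalities. Since the mass is finite, only finitely many of these conditions are restrictive. So all of this remains true in a neighbourhood of $\bar f_0$ for the norm of Theorem~\ref{main}.

Let $f$ be a maximal solution with such a datum. Given $t_n$ and $M_n$ with $n\ge0$, apply Proposition~\ref{step} to \eqref{rescale}. Call $t_{n+1}$ the time corresponding to $t'$, and put $M_{n+1}=M'M_n$. As long as the construction runs,
\begin{equation}\label{ratio}
\sigma^\delta M_n\le M_{n+1}\le(1-\mu)M_n,\qquad t_{n+1}-t_n\le H^{3/5}\sigma^{3n/2}/M_n.
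\end{equation}
For all $n\in J\Z$ so far defined, \eqref{init} holds, and $8M_n\le M_{n-J}\le N^\delta M_n$.

\begin{lem}\label{far}
Condition {\rm(C1)} holds at every step, as long as the solution exists.
\end{lem}

\begin{proof}
We prove by continuity that, for $n\in J\Z$ and $t\ge t_n$,
\begin{equation}\label{farbound}
\av{G_{n-1}}(t)\le2M_n,\qquad F(t,2N^3\sigma^n)\ge\tfrac12M_n\quad\text{if }n\ge-i_1J.
\end{equation}

\emph{These bounds imply {\rm(C1)} with room to spare.} Work in the units of step $n'$. Given $x\ge1$, choose $n\in J\Z$ with $X=\sigma^{n-n'}\in[x,Nx)$. Then
\[
F(x)\le2M_n/M_{n'}\le2X^\delta\le2H^{1/25}x^\delta.
\]
If $x\le L^{20}$, then $n-J\ge-i_1J$, and $F(2N^4X)\ge M_{n-J}/(2M_{n'})\ge4M_n/M_{n'}$. Hence $F(N^6x)-F(x)\ge2$. So all steps are controlled as long as \eqref{farbound} holds.

\emph{Improvement of the upper bound.} Fix $n\in J\Z$ and a step $n'\ge n$, and put $X=\sigma^{n-n'}$. In the units of this step, $G_{n-1}$ becomes a function $G$ which is constant on $[0,aX/\sigma]$ and proportional to $g$ beyond. We estimate $\av{\cL G}$.

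By \eqref{super}, the terms containing $P_j$ and $K_j$ are nonpositive, except those where the cutoff is differentiated. The cutoff points have the form $XN^i$. Those with $w_j\le X$ play no role. If $w_j\ge NX$, then $G\le C_\sigma X/w_j$ on $[w_j,2w_j]$, and \eqref{farbound} gives $F(2w_j)\le2(w_j/X)^\delta M_n/M_{n'}$. Such an index contributes at most
\[
C_\sigma(p_j+q_j)N^{\delta-1}M_n/M_{n'}.
\]
These indices satisfy $\sigma^j>X/N$. By \eqref{rates} and Lemma~\ref{delay}, the sum of their rates has time integral at most $H^2\min(1,N/X)$.

The operators $\cC_j$ give at most $C_\sigma H^{1/20}x^{-1}G\one_{x>aX/\sigma}$. On $x\le N$ this is absorbed by the negative term $q_{-1}D(K_{-1}G')$, as in \eqref{G}. On $x>N$ it is at most $C_\sigma H^{1/20}G/\max(N,X)$. The Coulomb term is at most $C_\sigma\varepsilon H^{1/20}G/X$.

By Proposition~\ref{reduced}, in the original units, $\av{G_{n-1}^\flat}$ increases during step $n'$ by at most
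\[
H^{-1}\min(1,N/X)M_n+CH^{-m}M_{n'}.
\]
The sum over $n'\ge n$ is $o(1)M_n$, because $J=O(\log H)$ and $M_{n'}$ decreases geometrically. With \eqref{init}, we get $\av{G_{n-1}}\le(1+o(1))M_n$.

\emph{Improvement of the lower bound.} Use the test function $\Theta(x/(N^3\sigma^n))$. In the units of step $n'$ it varies only on $[X',2X']$, where $X'=N^3X$. The diffusions $P_j$, $K_j$ which reach this set have $\sigma^j\ge X'/(2N^2)$. By \eqref{rates} and (C1), the time integral of $|\av{\cL\varphi}|$ over the step is at most
\[
C_\sigma H^{17/10}(X'/N^2)^{\delta-3/2}X'^{\delta}\le H^{-1};
\]
the Coulomb term and the operators $\cC_j$ obey the same bound. So $\av{\varphi^\flat}$ changes by $o(1)M_{n'}$ during the step, and by $o(1)M_n$ in total. Moreover $|\av{\varphi^\flat-\varphi}|\le C\ell M_{n-3J}\le C_H\ell M_n$. With \eqref{init}, we get $F(t,2N^3\sigma^n)\ge(\frac23-o(1))M_n$.
\end{proof}

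\begin{proof}[Proof of Theorem \ref{main}]
Suppose that only finitely many steps were completed. By Lemma~\ref{far} and Proposition~\ref{step}, the last step would be controlled up to the lifetime $T$. Then $T$ would be finite, and the $L^2$ norm would stay bounded by Lemma~\ref{L2}. This contradicts Proposition~\ref{local}.

So $t_n<T$ is defined for every $n\ge0$. By \eqref{ratio}, $t_{n+1}-t_n\le C_H\sigma^{(3/2-\delta)n}$, and $t_n$ has a finite limit. The rescaled density at time $t_n$ is loaded, hence
\[
F(t_n,2\sigma^n)\ge(1-\theta)M_n\ge(1-\theta)M_0\,\sigma^{\delta n}.
\]
In particular $\|f(t_n)\|_\infty\to\infty$, so the limit of $t_n$ is $T$. This proves (a) and (b).
\end{proof}

\end{document}
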